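\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Stable traveling waves near shear flows]{Stable traveling waves for the 2D Euler equation\\ near Couette flow and other shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

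\begin{abstract}
We study the 2D Euler equation in a periodic channel of arbitrary length. We show that Couette flow, and more generally every smooth shear flow with monotone vorticity, is a limit of smooth non-shear traveling waves that are orbitally stable in $L^2$ for all time. The convergence holds in the $H^{3/2}$ norm of the vorticity. The same is true of odd mixing layers that satisfy a spectral condition. It follows that inviscid damping fails on an open set of data inside every $H^{3/2}$ neighborhood of these flows. Near Couette flow, $3/2$ is the largest exponent for which such waves exist.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

\subsection{Motivation and background}
A small and very regular perturbation of Couette flow is mixed by the shear, and its velocity converges to a nearby shear flow. This is \emph{inviscid damping}. Lin and Zeng \cite{LZ} showed that it can fail when the vorticity perturbation is only small in $H^s$ with $s<3/2$, because there are non-shear steady states arbitrarily close to Couette flow in that norm.

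The existence of such states says nothing about their neighbors. They could all be unstable, and damping could still hold for a dense set of data. Two questions then arise. Are there \emph{stable} non-shear flows arbitrarily close to Couette flow? Does damping fail on an \emph{open} set of small perturbations? In this paper we answer both affirmatively in the periodic channel, up to and including the critical exponent $3/2$.

\subsection{The shear flows}
Fix $L>0$ and set $k=2\pi/L$, $\T=\R/L\mathbb{Z}$ and $\Omega=\T\times[0,1]$. We write the Euler equation as
\begin{equation}\label{eq:euler}
\p_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi=(\p_y\psi,-\p_x\psi),\qquad \omega=\Delta\psi,
\end{equation}
where $\psi$ is constant on each wall and the mean of $u_1$ does not depend on time. With this sign convention the shear flow $(U(y),0)$ has vorticity $U'$. We consider pairs $(U,c)$, with $U\in C^\infty([0,1])$ and $c\in\R$, of one of the following two types.
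\begin{itemize}
\item[(H1)] \emph{Monotone vorticity.} Either $U''\ge0$ and $c=\max U$, or $U''\le0$ and $c=\min U$.
\item[(H2)] \emph{Mixing layers.} The function $U'$ has no zeros, and $c=U(y_0)$ for some $y_0\in(0,1)$. The function $|U'|$ is nondecreasing on $[0,y_0]$ and nonincreasing on $[y_0,1]$, and $U'(y_0+z)=U'(y_0-z)$ whenever both sides are defined. Finally, the lowest Dirichlet eigenvalue on $(0,1)$ of
\[
-\p_y^2+k^2+\frac{U''}{U-c}
\]
is positive.
\end{itemize}
Condition (H1) is Rayleigh's stability criterion, and it includes Poiseuille flow. Condition (H2) includes $U=\tanh(a(y-y_0))$ for $0<a\le k$. Couette flow $U=y$ satisfies one of the two conditions for every $c\in[0,1]$.

\subsection{Main result}
We first give a short form of the result.

\begin{theorem}\label{thm:basic}
Let $(U,c)$ satisfy \emph{(H1)} or \emph{(H2)}, and let $\epsilon>0$. Then \eqref{eq:euler} has a smooth non-shear traveling wave $\omega_*(x-ct,y)$ with the following properties.
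\begin{itemize}
\item It is close to the shear flow: $\|\omega_*-U'\|_{H^{3/2}(\Omega)}<\epsilon$.
\item It is orbitally stable. There are $\delta_0,C>0$ such that every solution with $\omega_0\in L^\infty(\Omega)$ and $\|\omega_0-\omega_*\|_{L^2}\le\delta_0$ satisfies
\begin{equation}\label{eq:stab}
\sup_{t\in\R}\ \min_{\theta\in\T}\ \|\omega(t)-\omega_*(\cdot-\theta,\cdot)\|_{L^2}\le C\,\|\omega_0-\omega_*\|_{L^2}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:open}
Let $U$ be as above and let $0\le s\le3/2$. Every $H^s$ neighborhood of $U'$ contains a nonempty set of bounded initial vorticities, relatively open in the $H^s$ topology, whose solutions all satisfy
\[
\inf_{t\in\R}\|u_2(t)\|_{L^2}>0 .
\]
None of these solutions approaches a shear flow, even along a sequence of times.
\end{corollary}

Both statements follow from Theorem \ref{thm:main}, which also describes the waves.

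\begin{remark}
For $s>3/2$, every traveling wave of period $L$ with $\|\omega-1\|_{H^s}$ small enough is a shear flow \cite[Theorem 2]{LZ}. Therefore stable non-shear traveling waves accumulate at Couette flow in $H^s$ \emph{if and only if} $s\le 3/2$. We make no claim about damping for $s>3/2$.
\end{remark}

\begin{remark}
The perturbations in \eqref{eq:stab} have period $L$. They are subject to no condition on their sign, symmetry, support or distribution function. The constants $\delta_0$ and $C$ depend on the wave.
\end{remark}

\subsection{Inviscid damping and its obstructions}
Nonlinear damping near Couette flow in $\T\times\R$ was proved by Bedrossian and Masmoudi \cite{BM} for Gevrey perturbations. In the periodic channel it was proved by Ionescu and Jia \cite{IJ1,IJ2} and by Masmoudi and Zhao \cite{MZ}, for Gevrey perturbations of Couette flow and of a class of monotone shear flows.

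At low regularity, one kind of obstruction comes from special solutions. Besides the steady states of \cite{LZ}, there are the traveling waves of Castro and Lear \cite{CL}, which are also close to Couette flow in $H^s$ for $s<3/2$. Sinambela and Zhao \cite{SZ} studied how a perturbation at the same scale destabilizes a general monotone shear flow. Guo, Luo and Qin \cite{GLQ} found compactly supported waves near Couette flow in the infinite channel $\R\times[-1,1]$. These works do not prove stability of the non-shear flows.

A second kind of obstruction comes from conservation laws, and two results are closest to Corollary~\ref{cor:open}. In the periodic channel, Dolce and Drivas \cite{DD} found open sets of data that cannot converge to a shear flow. Their data are close to an arbitrary shear flow in the $L^1$ norm of the vorticity, but the perturbation is large in $L^p$ for every $p>1$, and it has large energy. For the flows in (H1) and (H2), we replace $L^1$ by $H^{3/2}$.

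In the infinite channel, Guo and Luo \cite{GL} recently obtained open sets of non-damping data near Couette flow that contain perturbations small in $H^s$, $s<3/2$. Their argument bounds the energy of the perturbation from below. Such a bound does not exclude damping in the periodic channel, where the energy can pass into a change of the shear profile.

\subsection{Tools and ideas behind the proof}
We modify the shear flow in three thin regions and then bifurcate.

First, under (H1), we make the vorticity constant near one wall and place the critical layer inside this flat region. The vorticity can then be arranged to be a \emph{single monotone} function $F$ of the stream function in the moving frame. This is what makes a Casimir available.

Second, we add a thin layer of vorticity around the critical level, just strong enough to create a neutral mode of period $L$. This way of producing a bifurcation point is due to Lin and Zeng \cite{LZ}, and thin layers are also the basis of \cite{CL,SZ}. We spread each of the first two modifications over many dyadic scales, which makes it small in the critical norm.

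Third, we change $F$ on a still thinner scale. The change is small in $C^2$ but large in $C^3$, and it forces the bifurcation to be supercritical. The bifurcating wave is then a nondegenerate local minimizer, up to translations, of a functional dual to the energy--Casimir functional.

\subsubsection{Comparison with Arnold's method}
A flow in the channel that satisfies the hypotheses of Arnold's theorems \cite{A} is necessarily a shear flow \cite{CDG}. Accordingly, the energy--Casimir functional is indefinite at our waves. We remove its bad direction by using the conservation of $\int\omega$ and $\int y\omega$. The use of a dual functional, and of additional conserved quantities to extend Arnold's second theorem, goes back to Wolansky and Ghil \cite{WG}; see also Lin \cite{Lin}.

\subsection{Stable non-shear flows in the literature}
Burton \cite{B} proved that isolated extremizers of the energy among rearrangements are stable. Liao, Lin and Zhu \cite{LLZ} proved the orbital stability of the Kelvin--Stuart cat's eyes in $\T\times\R$ under co-periodic perturbations. These form an explicit family that issues from the marginally stable $\tanh$ profile. In the periodic channel, Wang \cite{W} proved the orbital stability of explicit non-shear flows built from an eigenfunction of the Laplacian, under a restriction on the aspect ratio. Neither family approaches Couette flow.

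\subsection{Notation and organization of the paper}
We write $T_\theta f=f(\cdot-\theta,\cdot)$. Integrals without a domain are over $\Omega$, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. The space $X=H^1_0(\Omega)$ has norm $\|\varphi\|_X=\|\nabla\varphi\|$, and $\cA$ is the two-dimensional space of affine functions of $y$.

\subsubsection{Organization}
Section \ref{s:form} introduces the profiles and the dual functional. Section \ref{s:profile} constructs a profile with a neutral mode near the given shear flow. Section \ref{s:linear} treats the linear operator, Section \ref{s:bif} the bifurcation, and Section \ref{s:stab} the stability. The main theorem is assembled in Section \ref{s:main}. Two auxiliary lemmas are proved in Section \ref{s:app}.

\section{Formulation of the problem}\label{s:form}

\subsection{Conserved quantities and symmetries}
Let $\cG=(-\Delta)^{-1}$ with zero Dirichlet conditions. If $b$ is the mean of $u_1$, then
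\begin{equation}\label{eq:BS}
u=(b-\p_y\cG\omega,\ \p_x\cG\omega).
\end{equation}
For $\omega_0\in L^\infty$ and $b\in\R$ there is a unique global solution with bounded vorticity \cite{Y}. It satisfies $\omega\in C(\R;L^2)$ and conserves
\begin{equation}\label{eq:cons}
\int\omega\,\cG\omega,\qquad \int\omega\,\ell\quad(\ell\in\cA),\qquad \int g(\omega)\quad(g\in C(\R)).
\end{equation}
These are the energy, the total vorticity and the impulse, and the Casimirs.

The reflections $x\mapsto-x$ and $y\mapsto1-y$ are symmetries of the Euler equation. They replace $(U,c)$ by $(-U,-c)$ and by $(U(1-\cdot),c)$ respectively. We may therefore assume that
\begin{equation}\label{eq:norm}
U''\ge0,\quad c=U(1)\ge U(0)\quad\text{under (H1)},\qquad\qquad U'>0,\quad y_0\ge\tfrac12\quad\text{under (H2)}.
\end{equation}

\subsection{The profile function}
Given $y_0\in[\frac12,1)$, we use the variable
\[
z=y-y_0\in I=[-y_0,d],\qquad d=1-y_0\le y_0 .
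\]
A \emph{profile} is a function $W\in C^\infty(I)$. Its stream function $\Psi$ is defined by $\Psi''=W$ and $\Psi(0)=\Psi'(0)=0$. Quotients such as $\Psi'(z)/z$ are extended to $z=0$ by continuity.

\begin{definition}
A profile is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] $W$ is even on $[-d,d]$, $W'>0$ on $[-y_0,0)$, and $W''(0)<0$.
\item[(A2)] $\Psi'(z)/z>0$ on $I$. In particular $W(0)>0$.
\item[(A3)] Either $W>0$ on $I$, or $W(0)<\frac54W(d)$.
\end{itemize}
\end{definition}

Conditions (A2) and (A3) are open in the uniform norm of $W$. Whenever (A2) holds and $W'(0)=0$, we set
\begin{equation}\label{eq:V}
V=-\frac{W'}{\Psi'}\in C^\infty(I),\qquad \sigma(W)=\text{the lowest Dirichlet eigenvalue of }-\p_z^2+k^2-V\text{ on }I.
\end{equation}
The number $\sigma(W)$ depends continuously on $V$ in the uniform norm. For an admissible profile, $V>0$ on $I$. We call a profile \emph{marginal} if it is admissible and $\sigma(W)=0$.

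\subsection{The equation for the waves}
Let $\cF$ be the set of $F\in C^\infty(\R)$ such that $F'<0$ and $F''$ has compact support. For each such $F$ there are constants with
\[
0<m\le-F'\le M .
\]
Let $\Psi_F$ be the solution on $\R$ of $\Psi''=F(\Psi)$ with $\Psi(0)=\Psi'(0)=0$. It is even. We put $W_F=F(\Psi_F)$ and $V_F=-F'(\Psi_F)$, in agreement with \eqref{eq:V}. We call $F$ admissible or marginal if $W_F|_I$ is, and we write $\sigma(F)$ for $\sigma(W_F|_I)$. By Lemma \ref{lem:whitney}, every admissible profile is of the form $W_F|_I$.

\begin{remark}\label{rem:cont}
If $F_n\to F$ in $C^2_{\rm loc}(\R)$, then $\Psi_{F_n}\to\Psi_F$ in $C^4(I)$ and $V_{F_n}\to V_F$ uniformly on $I$. For a profile of the form $W_F$, condition (A1) follows from (A2). Hence $F_n\in\cF$ is admissible for large $n$ if $F$ is admissible.
\end{remark}

We look for smooth solutions of
\begin{equation}\label{eq:semi}
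\Delta\Psi_*=F(\Psi_*)\quad\text{in }\Omega,\qquad \Psi_*\text{ constant on each wall}.
\end{equation}
For such a solution, $\nabla^\perp\Psi_*$ is a steady Euler flow. Hence $u_*=\nabla^\perp\Psi_*+(c,0)$ gives a traveling wave $u_*(x-ct,y)$, with vorticity $\omega_*=F(\Psi_*)$.

\subsection{The dual functional}
Fix $F\in\cF$ and drop the subscripts from $\Psi_F,W_F,V_F$. Choose $P$ with $P'=-F$, and define
\[
N(z,s)=P(\Psi(z)+s)-P(\Psi(z))+W(z)s .
\]
Then
\begin{equation}\label{eq:N}
N_s=W-F(\Psi+s),\qquad m\le N_{ss}\le M,\qquad N(z,0)=N_s(z,0)=0,\qquad N_{ss}(z,0)=V .
\end{equation}
For $\varphi\in X$, let $\ell(\varphi)\in\cA$ be the unique minimizer of the uniformly convex function $\ell\mapsto\int N(z,\varphi+\ell)$. It is characterized by
\begin{equation}\label{eq:ell}
\int N_s(z,\varphi+\ell(\varphi))\,\ell=0\qquad\text{for all }\ell\in\cA .
\end{equation}
Our functional is
\begin{equation}\label{eq:J}
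J(\varphi)=\frac12\|\nabla\varphi\|^2-\int N(z,\varphi+\ell(\varphi)),\qquad\varphi\in X .
\end{equation}

All the $s$-derivatives of $N$ of order at least two are bounded, and $H^1(\Omega)\subset L^p(\Omega)$ for every finite $p$. So $\int N(z,\cdot)$ is $C^\infty$ on $H^1(\Omega)$. By the implicit function theorem, $\ell(\cdot)$ and $J$ are $C^\infty$ on $X$. Both are invariant under $T_\theta$. Differentiating \eqref{eq:ell} shows that $-D\ell(\varphi)$ is the orthogonal projection onto $\cA$ for the weight $N_{ss}(z,\varphi+\ell(\varphi))$. Consequently
\begin{equation}\label{eq:lip}
\|\ell(\varphi)-\ell(\tilde\varphi)\|\le\sqrt{M/m}\,\|\varphi-\tilde\varphi\| .
\end{equation}

By \eqref{eq:ell}, a function $\varphi\in X$ is a critical point of $J$ exactly when
\begin{equation}\label{eq:EL}
-\Delta\varphi=N_s(z,\varphi+\ell(\varphi)).
\end{equation}
In that case $\Psi_*=\Psi+\varphi+\ell(\varphi)$ solves \eqref{eq:semi}, and it is smooth up to the boundary by elliptic regularity. The critical point $\varphi=0$ corresponds to the shear flow.

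\section{Construction of a marginal profile}\label{s:profile}

\begin{proposition}\label{prop:profile}
Let $(U,c)$ satisfy \emph{(H1)} or \emph{(H2)}, normalized as in \eqref{eq:norm}, and let $\epsilon>0$. There are $y_0\in[\frac12,1)$ and a marginal profile $W$ such that
\begin{equation}\label{eq:close}
\|\Psi'(\cdot-y_0)-(U-c)\|_{H^{5/2}(0,1)}<\epsilon,\qquad \|W'\|_{L^\infty}<\|U''\|_{L^\infty}+\epsilon .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. A stable base profile.} We first find $y_0$ and a profile $W_0$ that is even on $[-d,d]$, is nondecreasing on $[-y_0,0]$, and satisfies (A2), (A3), \eqref{eq:close} and $\sigma(W_0)>0$. Under (H2), the profile $W_0(z)=U'(y_0+z)$ has all these properties.

Assume (H1). After adding to $U$ a small positive multiple of $y$, and changing $c=U(1)$ accordingly, we may suppose that $U(1)>U(0)$. Take $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Define
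\[
\chi_n(y)=\frac1n\sum_{j=1}^n\chi\big(2^j(1-y)\big),\qquad w(y)=U'(0)+\int_0^y(1-\chi_n)U'' .
\]
Then $0\le w'\le U''$, and $w$ is constant on $[1-2^{-n},1]$. Lemma \ref{lem:dyadic} gives $\|\chi_n\|_{H^{1/2}}\le Cn^{-1/2}$, so $w\to U'$ in $H^{3/2}(0,1)$ as $n\to\infty$. Fix $n$ so large that $w$ is as close to $U'$ as we need, and in particular $\int_0^1w>0$.

The function $h(y)=\int_y^1w$ is concave, with $h(0)>0$ and $h(1)=0$. Hence $h>0$ on $[0,1)$ and $w(1)>0$. Let $0<d<2^{-n-1}$ and $y_0=1-d$, and put $W_0(z)=w(y_0+z)$. This profile is nondecreasing, and it is constant on $[-d,d]$. It satisfies the second alternative in (A3). Its stream function is given by
\[
\Psi_0'(y-y_0)=d\,w(1)-h(y).
\]
The right-hand side is a convex function of $y$ that vanishes at $y_0$ with slope $w(1)>0$. It is negative at $y=0$ if $d$ is small. This gives (A2). Since $U(y)-c=-\int_y^1U'$, we also obtain \eqref{eq:close} for small $d$.

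Because $w'$ vanishes near $y=1$, the potential $V_0=w'/(h-d\,w(1))$ converges uniformly to $w'/h$ as $d\to0$. The operator $-\p_y^2-w'/h$ is nonnegative on $H^1_0(0,1)$, since $h$ is a positive solution of $-h''=(w'/h)h$ on $(0,1)$. Thus $\sigma(W_0)>k^2/2$ for small $d$, and we fix such a $d$.

\smallskip
\emph{Step 2. Strict monotonicity.} For $\tau>0$, the profile $W_1=W_0-\tau z^2$ satisfies (A1). The potential $V=(-W'/z)/(\Psi'/z)$ depends continuously on $\tau$. We fix $\tau$ so small that $W_1$ is admissible and satisfies \eqref{eq:close} and $\sigma(W_1)>0$.

\smallskip
\emph{Step 3. The layer.} Let $g\not\equiv0$ be a smooth odd function, nonnegative for $z>0$ and supported in $\{d/4<|z|<d/2\}$. With a new integer $n$, put
\[
B_n(z)=n^{-3/4}\sum_{j=1}^n\int_z^\infty g(2^j\zeta)\dd\zeta .
\]
The function $B_n$ is even and nonnegative. It is nonincreasing for $z\ge0$, constant near $0$, and supported in $[-d/4,d/4]$. The functions $g(2^j\cdot)$ have disjoint supports. Together with Lemma \ref{lem:dyadic}, this gives
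\begin{equation}\label{eq:B}
\|B_n\|_{C^1}+\|B_n\|_{H^{3/2}}\le Cn^{-1/4},\qquad \int_0^d\frac{|B_n'(z)|}{z}\dd z=n^{1/4}\int_0^\infty\frac{g(z)}z\dd z .
\end{equation}
By the first bound, if $n$ is large then $W_1+\alpha B_n$ is admissible and satisfies \eqref{eq:close} for every $\alpha\in[0,1]$.

For $\alpha=1$ we have $\Psi'(z)/z\le W_1(0)+1$, and therefore
\[
V(z)\ge\frac{|B_n'(z)|}{(W_1(0)+1)\,|z|}.
\]
Fix $f\in H^1_0(I)$ with $f=1$ on $[-d/4,d/4]$. By the second formula in \eqref{eq:B},
\[
\int_I\big((f')^2+k^2f^2-Vf^2\big)\dd z\to-\infty\qquad\text{as }n\to\infty .
\]
So we can fix $n$ with $\sigma(W_1+B_n)<0$. The map $\alpha\mapsto\sigma(W_1+\alpha B_n)$ is continuous and is positive at $\alpha=0$. It therefore vanishes at some $\alpha\in(0,1)$, and $W=W_1+\alpha B_n$ is the required profile.
\end{proof}

\section{Analysis of the linear operator}\label{s:linear}

By \eqref{eq:N} and the description of $D\ell$, the Hessian of $J$ at the origin is the quadratic form
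\begin{equation}\label{eq:Q}
Q(\varphi)=\|\nabla\varphi\|^2-\min_{\ell\in\cA}\int V(\varphi+\ell)^2 .
\end{equation}
The minimization over $\ell$ affects only the mean of $\varphi$ in $x$.

\subsection{The zero mode}
Without $\ell$, the form would have a negative direction in the zero mode at every marginal profile. The next lemma shows that the minimization removes it.

\begin{lemma}\label{lem:zero}
For every admissible profile there is $q<1$ such that
\[
\min_{\ell\in\cA}\int_IV(f+\ell)^2\dd z\le q\int_I(f')^2\dd z\qquad\text{for all }f\in H^1_0(I).
\]
\end{lemma}

\begin{proof}
Let $S$ be $[-y_0,0]$ or $[0,d]$, and let $p$ be its nonzero endpoint. The function $h=|\Psi'|$ solves $-h''=Vh$ on $S$ and vanishes only at $0$. Its outward derivative at $p$ is $\p_nh(p)=W(p)$.

Consider $-\p_z^2-V$ on $S$, with the Dirichlet condition at $0$ and either the Dirichlet or the Neumann condition at $p$. Let $\mu$ be its lowest eigenvalue and $\phi$ a positive eigenfunction. Green's formula gives
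\[
\mu\int_S\phi h\dd z=\phi(p)W(p)-h(p)\,\p_n\phi(p).
\]
Hence $\mu>0$ in the Dirichlet case. The same holds in the Neumann case if $W(p)>0$. When $\mu>0$, every $g$ in the form domain satisfies
\begin{equation}\label{eq:half}
\int_SVg^2\dd z\le\Big(1+\frac{\mu}{\max V}\Big)^{-1}\int_S(g')^2\dd z .
\end{equation}

If $W>0$ on $I$, we take $\ell=-f(0)$ and apply the Neumann case of \eqref{eq:half} to $g=f+\ell$ on both intervals. This proves the lemma under the first alternative in (A3).

Suppose now that $W(0)<\frac54W(d)$. Take $\ell=-f(0)(z+y_0)/y_0$, so that $g=f+\ell$ vanishes at $-y_0$ and at $0$. On $[-y_0,0]$ we use the Dirichlet case of \eqref{eq:half}, together with
\[
\int_{-y_0}^0(g')^2\dd z=\int_{-y_0}^0(f')^2\dd z-\frac{f(0)^2}{y_0}\le\int_{-y_0}^0(f')^2\dd z .
\]
On $[0,d]$ we have $\Psi'(z)\ge zW(d)>0$ for $z>0$, and $g(z)^2\le z\int_0^d(g')^2$. Therefore
\[
\int_0^dVg^2\dd z\le\frac{W(0)-W(d)}{W(d)}\int_0^d(g')^2\dd z .
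\]
Since $f(d)=0$, we have $|f(0)|\le\sqrt d\,\|f'\|_{L^2(0,d)}$. It follows that
\[
\|g'\|_{L^2(0,d)}\le\Big(1+\frac d{y_0}\Big)\|f'\|_{L^2(0,d)}\le2\|f'\|_{L^2(0,d)} .
\]
As $4(W(0)-W(d))/W(d)<1$, the lemma follows.
\end{proof}

\subsection{The kernel}
Let $F$ be marginal. Let $e$ be the Dirichlet eigenfunction in \eqref{eq:V} with eigenvalue $0$, chosen positive inside $I$ and normalized in $L^2(I)$. Set
\[
E(x,z)=e(z)\cos kx,\qquad K=\operatorname{span}\{e\cos kx,\ e\sin kx\},
\]
and let $K^\perp$ be the $L^2$-orthogonal complement of $K$ in $X$. Note that
\begin{equation}\label{eq:E}
-\Delta E=VE,\qquad\int VE\,\ell=0\quad\text{for all }\ell\in\cA .
\end{equation}

\begin{lemma}\label{lem:kernel}
The kernel of $Q$ is $K$, and there is $\kappa_0>0$ with $Q(w)\ge\kappa_0\|w\|_X^2$ for all $w\in K^\perp$. The same $\kappa_0$ works for all marginal profiles whose potential is uniformly close enough to $V$.
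\end{lemma}

\begin{proof}
By \eqref{eq:E}, $K$ is contained in the kernel. The form $Q$ is diagonal in the Fourier modes in $x$, and Lemma \ref{lem:zero} controls the zero mode. On the mode $n\ge1$, the form is that of $-\p_z^2+n^2k^2-V$. For $n\ge2$ this operator is bounded below by $3k^2$. For $n=1$ it is bounded below, on the orthogonal complement of $e$, by its second eigenvalue, which is positive.

Thus $Q(w)\ge\kappa'\|w\|^2$ on $K^\perp$ for some $\kappa'>0$. Combining this with $Q(w)\ge\|w\|_X^2-(\max V)\|w\|^2$ gives the lower bound. The best constant $q$, the second eigenvalue and $\max V$ all depend continuously on $V>0$ in the uniform norm. This proves the last assertion.
\end{proof}

\subsection{Crossing of the eigenvalue}
Our bifurcation parameter is a dilation. For $F\in\cF$ and $\lambda>0$, put $F^\lambda(s)=F(\lambda^2s)$. Then
\[
\Psi_{F^\lambda}(z)=\lambda^{-2}\Psi_F(\lambda z),\qquad V_{F^\lambda}(z)=\lambda^2V_F(\lambda z).
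\]

\begin{lemma}\label{lem:cross}
Let $F$ be marginal and let $\lambda$ be close to $1$. Then $\sigma(F^\lambda)>0$ if $\lambda<1$, and $\sigma(F^\lambda)<0$ if $\lambda>1$.
\end{lemma}

\begin{proof}
Let $\mu(\lambda)$ be the lowest Dirichlet eigenvalue of $-\p_z^2-V_F$ on $\lambda I$. By scaling, $\sigma(F^\lambda)=k^2+\lambda^2\mu(\lambda)$. We have $\mu(1)=-k^2$. Moreover $\mu$ is strictly decreasing, because the intervals $\lambda I$ increase with $\lambda$. Both inequalities follow.
\end{proof}

\section{Supercritical bifurcation}\label{s:bif}

\subsection{Reduction to the kernel}
Let $F$ be marginal. We denote by $N_\lambda$, $\ell_\lambda$, $J_\lambda$ and $Q_\lambda$ the objects associated with $F^\lambda$. We have $N_\lambda(z,s)=\lambda^{-2}N(\lambda z,\lambda^2s)$, and each derivative of this function in $(\lambda,s)$ grows at most polynomially in $s$. So $J_\lambda(\varphi)$ and $\ell_\lambda(\varphi)$ are $C^\infty$ in $(\lambda,\varphi)$.

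By Lemma \ref{lem:kernel}, the map $w\mapsto J_\lambda(\zeta+w)$ is uniformly convex on a fixed small ball of $K^\perp$, provided that $\zeta\in K$ is small and $\lambda$ is close to $1$. By the implicit function theorem it has a unique critical point $w(\zeta,\lambda)$ in that ball, which depends smoothly on $(\zeta,\lambda)$. For all $w$ in the ball,
\begin{equation}\label{eq:convex}
J_\lambda(\zeta+w)\ge J_\lambda(\zeta+w(\zeta,\lambda))+\frac{\kappa_0}4\|w-w(\zeta,\lambda)\|_X^2 .
\end{equation}
Uniqueness gives $w(0,\lambda)=0$ and $w(T_\theta\zeta,\lambda)=T_\theta w(\zeta,\lambda)$. Since $K$ is the kernel of $Q$, we also have $D_\zeta w(0,1)=0$. The reduced function
\[
j(r,\lambda)=J_\lambda\big(rE+w(rE,\lambda)\big)
\]
is smooth. It is even in $r$, because $T_{L/2}E=-E$.

\subsection{The quartic coefficient}

\begin{lemma}\label{lem:beta}
We have $j(r,1)=\beta(F)r^4+O(r^5)$, where
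\begin{equation}\label{eq:beta}
\beta(F)=\frac L{64}\int_IF'''(\Psi)\,e^4\dd z+R .
\end{equation}
The remainder $R$ is bounded in terms of $L$ and of upper bounds for $\|F''(\Psi)\|_{L^\infty(I)}$, $\|e\|_{L^\infty}$, $\max V$, $1/\min V$ and $1/\kappa_0$.
\end{lemma}

\begin{proof}
We know that $D_\zeta w(0,1)=0$, and \eqref{eq:E} gives $D\ell(0)E=0$. So we can write
\[
w(rE,1)=r^2w_2+O(r^3),\qquad \ell\big(rE+w(rE,1)\big)=r^2\ell_2+O(r^3).
\]
Put $v=w_2+\ell_2$. In \eqref{eq:J} we insert the expansion
\[
N(z,s)=\tfrac12Vs^2-\tfrac16F''(\Psi)s^3-\tfrac1{24}F'''(\Psi)s^4+O(|s|^5).
\]
By \eqref{eq:E}, all the terms of the quadratic part that contain $E$ cancel. Also $\int F''(\Psi)E^3=0$. Since $\int_\T\cos^4kx\dd x=3L/8$, we obtain \eqref{eq:beta} with
\[
R=\frac12\|\nabla w_2\|^2-\frac12\int Vv^2+\frac12\int F''(\Psi)E^2v .
\]

It remains to bound $w_2$ and $\ell_2$. Let $\gamma=\frac12F''(\Psi)E^2$. At order $r^2$, the equations that define $\ell(\cdot)$ and $w(\cdot,1)$ read
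\[
\int(Vv-\gamma)\,\ell=0\quad(\ell\in\cA),\qquad\qquad\int\nabla w_2\cdot\nabla w=\int(Vv-\gamma)\,w\quad(w\in K^\perp).
\]
Let $\Pi$ be the orthogonal projection onto $\cA$ for the weight $V$. The first equation says that $\ell_2=-\Pi w_2+\Pi(\gamma/V)$. The second one, with $w=w_2$, then becomes
\[
Q(w_2)=\int\big(V\,\Pi(\gamma/V)-\gamma\big)\,w_2 .
\]
Lemma \ref{lem:kernel} now bounds $\|w_2\|_X$, and hence $\|\ell_2\|$ and $|R|$, by the stated quantities.
\end{proof}

\subsection{Making the coefficient positive}
Only the first term of \eqref{eq:beta} involves $F'''$. We use this to control the sign of $\beta$.

\begin{proposition}\label{prop:sign}
Every marginal $F\in\cF$ is a limit in $C^2_{\rm loc}(\R)$ of marginal functions $\tilde F\in\cF$ with $\beta(\tilde F)>0$.
\end{proposition}

\begin{proof}
Take $f\in C_c^\infty((1,2))$ with $f\ge0$ and $f\not\equiv0$. For small $\nu>0$, set
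\[
F_\nu(s)=F(s)+\nu^{9/4}f(s/\nu).
\]
Then $F_\nu\in\cF$ and $\|F_\nu-F\|_{C^2(\R)}\le C\nu^{1/4}$. Fix any small $\alpha>0$. By Lemma \ref{lem:cross} and Remark \ref{rem:cont},
\[
\sigma(F_\nu^{1-\alpha})>0>\sigma(F_\nu^{1+\alpha})
\]
for all small $\nu$. Hence there are $\lambda_\nu\to1$ such that $\tilde F_\nu=F_\nu^{\lambda_\nu}$ is marginal, and $\tilde F_\nu\to F$ in $C^2_{\rm loc}$.

Let $\Psi_\nu$ and $e_\nu$ be the stream function and the eigenfunction of $\tilde F_\nu$. Then $\Psi_\nu\to\Psi$ in $C^4(I)$, and the potentials converge uniformly. Since the lowest eigenvalue is simple, $e_\nu\to e$ uniformly. By Lemmas \ref{lem:kernel} and \ref{lem:beta}, the remainders $R$ stay bounded as $\nu\to0$. On the other hand,
\[
\tilde F_\nu'''(\Psi_\nu)=O(1)+\lambda_\nu^6\,\nu^{-3/4}f'''\big(\lambda_\nu^2\Psi_\nu/\nu\big)\qquad\text{on }I .
\]
By (A2), $\Psi_\nu(z)\ge z^2/C$ uniformly in $\nu$, so the last term is supported where $|z|\le C\sqrt\nu$. We substitute $z=\sqrt\nu\,\xi$ and note that $\lambda_\nu^2\Psi_\nu(\sqrt\nu\,\xi)/\nu\to W(0)\xi^2/2$ locally uniformly. This yields
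\[
\lim_{\nu\to0}\nu^{1/4}\int_I\tilde F_\nu'''(\Psi_\nu)\,e_\nu^4\dd z
=e(0)^4\int_\R f'''\Big(\frac{W(0)\xi^2}2\Big)\dd\xi
=e(0)^4\sqrt{\frac2{W(0)}}\int_0^\infty f'''(s)\,s^{-1/2}\dd s .
\]
Three integrations by parts give
\[
\int_0^\infty f'''(s)\,s^{-1/2}\dd s=\frac{15}8\int_0^\infty f(s)\,s^{-7/2}\dd s>0 .
\]
Therefore $\beta(\tilde F_\nu)\to+\infty$ as $\nu\to0$.
\end{proof}

\subsection{The branch of local minimizers}

\begin{proposition}\label{prop:min}
Let $F$ be marginal with $\beta(F)>0$. For every $\lambda>1$ close enough to $1$, the functional $J_\lambda$ has a critical point $\varphi_\lambda$ with the following properties.
\begin{enumerate}
\item There are numbers $r_\lambda>0$ such that, as $\lambda\downarrow1$, we have $r_\lambda\to0$ and
\[
v_\lambda:=r_\lambda^{-1}\big(\varphi_\lambda+\ell_\lambda(\varphi_\lambda)\big)\to E\qquad\text{in }C^n(\Omega)\text{ for every }n .
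\]
\item There are $\kappa,\rho_0>0$, depending on $\lambda$, such that
\begin{equation}\label{eq:growth}
J_\lambda(\varphi)\ge J_\lambda(\varphi_\lambda)+\kappa\,\rho(\varphi)^2\qquad\text{whenever}\qquad\rho(\varphi):=\min_{\theta}\|\varphi-T_\theta\varphi_\lambda\|_X\le\rho_0 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The function $p(r,\lambda)=\p_rj(r,\lambda)/r$ is smooth and even in $r$. By Lemma \ref{lem:beta}, $p(0,1)=0$ and $\p_r^2p(0,1)=8\beta$, where $\beta=\beta(F)$. Hence
\[
\p_rp(r,\lambda)\ge4\beta r\qquad\text{for small }r\ge0\text{ and }\lambda\text{ close to }1 .
\]

Next, differentiating the definition of $j$ twice gives
\[
p(0,\lambda)=\p_r^2j(0,\lambda)=\min_{w\in K^\perp}Q_\lambda(E+w).
\]
Let $e^\lambda>0$ be the first eigenfunction for $F^\lambda$. If $\lambda>1$, then $Q_\lambda(e^\lambda\cos kx)<0$ by Lemma \ref{lem:cross}. The projection of $e^\lambda\cos kx$ onto $K$ is a positive multiple of $E$, so $p(0,\lambda)<0$.

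It follows that $p(\cdot,\lambda)$ has a unique small positive zero $r_\lambda$, and that $r_\lambda\to0$ as $\lambda\downarrow1$. At this point
\begin{equation}\label{eq:jrr}
\p_rj(r_\lambda,\lambda)=0,\qquad\p_r^2j(r_\lambda,\lambda)=r_\lambda\,\p_rp(r_\lambda,\lambda)>0 .
\end{equation}
We set $\varphi_\lambda=r_\lambda E+w(r_\lambda E,\lambda)$.

If $\rho(\varphi)$ is small, we can write $\varphi=T_\theta(rE+w)$ with $r$ close to $r_\lambda$ and with $w\in K^\perp$ in the ball where \eqref{eq:convex} holds. By \eqref{eq:convex} and \eqref{eq:jrr}, for some $\kappa_1>0$,
\[
J_\lambda(\varphi)-J_\lambda(\varphi_\lambda)\ge\frac{\kappa_0}4\|w-w(rE,\lambda)\|_X^2+\kappa_1(r-r_\lambda)^2 .
\]
Since $w(\cdot,\lambda)$ is Lipschitz, the right-hand side is at least $\kappa\|rE+w-\varphi_\lambda\|_X^2$ for some $\kappa>0$. This proves \eqref{eq:growth}. In particular $\varphi_\lambda$ is a local minimizer, and hence a critical point.

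Finally, $w(0,\lambda)=0$ and $D_\zeta w(0,1)=0$ imply that $\varphi_\lambda/r_\lambda\to E$ in $X$. Likewise $\ell_\lambda(0)=0$ and $D\ell(0)E=0$ imply that $\ell_\lambda(\varphi_\lambda)/r_\lambda\to0$. Thus $v_\lambda\to E$ in $H^1$. By \eqref{eq:EL},
\[
-\Delta(\varphi_\lambda/r_\lambda)=v_\lambda\int_0^1\p_s^2N_\lambda(z,\alpha r_\lambda v_\lambda)\dd\alpha .
\]
The right-hand side is bounded in every $L^p$ with $p<\infty$, uniformly in $\lambda$. The $W^{2,p}$ and Schauder estimates then bound $v_\lambda$ in every $C^n(\Omega)$, and (1) follows by interpolation.
\end{proof}

\section{Orbital stability}\label{s:stab}

We now transfer the inequality \eqref{eq:growth} to the Euler evolution. In this section $F\in\cF$ is fixed and the parameter $\lambda$ is omitted.

\begin{proposition}\label{prop:stab}
Let $\varphi_*$ be a critical point of $J$ that satisfies \eqref{eq:growth} in place of $\varphi_\lambda$. Put $\ell_*=\ell(\varphi_*)$ and $\omega_*=F(\Psi+\varphi_*+\ell_*)$. Then there are $\delta_0,C>0$ such that \eqref{eq:stab} holds for every solution with $\omega_0\in L^\infty$ and $\|\omega_0-\omega_*\|\le\delta_0$.
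\end{proposition}

\begin{proof}
Write $\delta=\|\omega_0-\omega_*\|$, $\eta(t)=W-\omega(t)$ and $\eta_*=W-\omega_*$. By \eqref{eq:N}, \eqref{eq:ell} and \eqref{eq:EL},
\begin{equation}\label{eq:etastar}
\eta_*=N_s(z,\varphi_*+\ell_*)=-\Delta\varphi_*,\qquad\int\eta_*\,\ell=0\quad(\ell\in\cA).
\end{equation}

\emph{Step 1. A conserved functional.} Let $N^*(z,p)=\sup_s\,(ps-N(z,s))$, and let $P^*$ be the Legendre transform of $P$. Define
\[
\cL(\eta)=\int N^*(z,\eta)-\frac12\int\eta\,\cG\eta-\int\eta\,\ell_* .
\]
From the definition of $N$ we get $N^*(z,W-\omega)=P^*(-\omega)+\omega\Psi+P(\Psi)$. Hence
\[
\cL(W-\omega)=\int P^*(-\omega)-\frac12\int\omega\,\cG\omega+\int\omega\,(\Psi+\cG W+\ell_*)+\text{constant}.
\]
Since $\Psi+\cG W\in\cA$, each term is one of the quantities in \eqref{eq:cons}. So $\cL(\eta(t))$ does not depend on $t$.

\smallskip
\emph{Step 2. Upper and lower bounds.} We have $1/M\le N^*_{pp}\le1/m$. Taylor's formula for $N^*$ at the point $N_s(z,s)$ therefore gives, for all $p,s\in\R$,
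\begin{equation}\label{eq:fenchel}
\frac{(p-N_s(z,s))^2}{2M}\le N^*(z,p)-ps+N(z,s)\le\frac{(p-N_s(z,s))^2}{2m}.
\end{equation}
We use the right inequality with $p=\eta(0)$ and $s=\varphi_*+\ell_*$. Since $\int\eta\varphi_*-\frac12\int\eta\,\cG\eta\le\frac12\|\nabla\varphi_*\|^2$ for every $\eta\in L^2$, we obtain
\begin{equation}\label{eq:upper}
\cL(\eta(0))\le J(\varphi_*)+\frac{\delta^2}{2m}.
\end{equation}
Now put $\varphi=\cG\eta(t)$, and use the left inequality with $p=\eta(t)$ and $s=\varphi+\ell(\varphi)$. We obtain
\begin{equation}\label{eq:lower}
\cL(\eta(t))\ge J(\varphi)+\int\eta(t)\big(\ell(\varphi)-\ell_*\big)+\frac{D(t)^2}{2M},\qquad D(t):=\big\|\eta(t)-N_s(z,\varphi+\ell(\varphi))\big\| .
\end{equation}

Let $\rho(t)=\rho(\cG\eta(t))$. For each fixed $\ell\in\cA$, \eqref{eq:cons} and \eqref{eq:etastar} give
\[
\Big|\int\eta(t)\,\ell\Big|=\Big|\int(\eta(0)-\eta_*)\,\ell\Big|\le\delta\,\|\ell\| .
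\]
By \eqref{eq:lip} and the translation invariance of $\ell(\cdot)$, we have $\|\ell(\varphi)-\ell_*\|\le C\rho(t)$. So the integral in \eqref{eq:lower} is at most $C\delta\rho(t)$ in absolute value.

\smallskip
\emph{Step 3. Conclusion.} At every time with $\rho(t)\le\rho_0$, the inequalities \eqref{eq:growth}, \eqref{eq:upper} and \eqref{eq:lower} yield
\[
\kappa\rho(t)^2+\frac{D(t)^2}{2M}\le\frac{\delta^2}{2m}+C\delta\rho(t),
\]
and hence $\rho(t)+D(t)\le C_1\delta$. The function $\rho(t)$ is continuous, and $\rho(0)\le C_2\delta$ because $\varphi_*=\cG\eta_*$. Choose $\delta_0$ with $(C_1+C_2)\delta_0<\rho_0$. Then $\rho(t)$ never reaches $\rho_0$, and $\rho(t)+D(t)\le C_1\delta$ for all $t\in\R$.

Let $\theta$ attain the minimum in $\rho(t)$. By \eqref{eq:etastar}, \eqref{eq:lip} and $N_{ss}\le M$,
\[
\|\omega(t)-T_\theta\omega_*\|=\|\eta(t)-T_\theta\eta_*\|\le D(t)+M\big\|\varphi+\ell(\varphi)-T_\theta\varphi_*-\ell_*\big\|\le C\delta .\qedhere
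\]
\end{proof}

\section{Main theorem}\label{s:main}

We can now state the full result, which contains Theorem \ref{thm:basic}.

\begin{theorem}\label{thm:main}
Let $L>0$, let $(U,c)$ satisfy \emph{(H1)} or \emph{(H2)}, and let $\epsilon>0$. The Euler equation in $\Omega$ has a traveling wave $u_*(x-ct,y)$ with $u_*\in C^\infty(\Omega)$, and there are $\delta_0,C>0$, such that the following holds. Here $\omega_*$ is the vorticity of $u_*$.
\begin{enumerate}
\item $\|u_*-(U,0)\|_{H^{5/2}}+\|\omega_*-U'\|_{H^{3/2}}<\epsilon$ and $\|\nabla\omega_*\|_{L^\infty}<\|U''\|_{L^\infty}+\epsilon$.
\item The wave has minimal period $L$. The field $u_*-(c,0)$ has exactly two zeros in $\Omega$, a nondegenerate center and a nondegenerate saddle.
\item Every solution with $\omega_0\in L^\infty$ and $\|\omega_0-\omega_*\|\le\delta_0$ satisfies \eqref{eq:stab} and
\[
\inf_{t\in\R}\|u_2(t)\|\ge\tfrac12\|u_{*,2}\|>0 .
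\]
\item If $c\ne0$, $\omega_0\in L^\infty$ and $\|u(0)-u_*\|_{H^1}$ is small enough, then $u(t)$ has no limit in $L^2$ as $t\to\infty$. In particular it does not converge to any steady state.
\end{enumerate}
\end{theorem}

\begin{remark}
For Couette flow, (1) says that the waves are also close in the $C^1$ norm of the vorticity. Taking $U=y-\frac12$ and $c=0$ gives stable \emph{steady} cat's eyes. We do not assert that the particular flows constructed in \cite{LZ} or \cite{CL} are stable.
\end{remark}

The rest of this section is the proof of Theorem \ref{thm:main}. We assume \eqref{eq:norm}.

\subsection{Distance of the wave to the shear flow}
Let $\epsilon'>0$ be small compared with $\epsilon$. We make three choices, in the following order.

First, Proposition \ref{prop:profile} gives a marginal profile that satisfies \eqref{eq:close} with $\epsilon'$ in place of $\epsilon$. By Lemma \ref{lem:whitney}, it is $W_F|_I$ for some $F\in\cF$.

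Second, by Proposition \ref{prop:sign} and Remark \ref{rem:cont}, we can replace $F$ by a marginal function with $\beta(F)>0$ without losing \eqref{eq:close}.

Third, we take $\lambda>1$ close to $1$ and define, with the notation of Proposition \ref{prop:min},
\begin{equation}\label{eq:wave}
\Psi_*=\Psi_{F^\lambda}+r_\lambda v_\lambda,\qquad u_*=\nabla^\perp\Psi_*+(c,0).
\end{equation}
The function $\Psi_*$ solves \eqref{eq:semi} with $F^\lambda$ in place of $F$, so $u_*$ is a smooth traveling wave of speed $c$. As $\lambda\downarrow1$, we have $\Psi_*\to\Psi_F$ in every $C^n(\Omega)$. Together with \eqref{eq:close}, this proves (1).

\subsection{The streamlines}
Since $v_\lambda\to e(z)\cos kx$, the first Fourier mode of $u_{*,2}=-r_\lambda\p_xv_\lambda$ is not zero when $\lambda$ is close to $1$. So the wave is not a shear flow, and its minimal period is $L$.

By (A2) and \eqref{eq:wave}, the zeros of $\p_z\Psi_*$ form a smooth graph $z=Z(x)$. On this graph $\p_z^2\Psi_*>0$, and $Z\to0$ in $C^1$ as $\lambda\downarrow1$. Along it,
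\[
g(x):=r_\lambda^{-1}\p_x\Psi_*(x,Z(x))\longrightarrow-k\,e(0)\sin kx\qquad\text{in }C^1(\T).
\]
Hence $g$ has exactly two zeros, and $g'$ has opposite signs at them. At these points the Hessian determinant of $\Psi_*$ equals $r_\lambda\,g'\,\p_z^2\Psi_*$. So one of them is a nondegenerate minimum and the other is a nondegenerate saddle. This proves (2).

\subsection{Stability and failure of damping}
Propositions \ref{prop:min} and \ref{prop:stab}, applied to $F^\lambda$, give \eqref{eq:stab}. By \eqref{eq:BS} and \eqref{eq:stab},
\[
\|u_2(t)\|\ge\|u_{*,2}\|-C\|\omega_0-\omega_*\|\qquad\text{for all }t\in\R .
\]
After decreasing $\delta_0$, we obtain (3).

To prove (4), suppose that $u(t)\to u_\infty$ in $L^2$. Let $v$ be a smooth divergence-free field tangent to the walls. The function $\int u(t)\cdot v$ is bounded, and its time derivative $\int(u\cdot\nabla v)\cdot u$ converges. The limit must be zero, so
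\begin{equation}\label{eq:steady}
\int(u_\infty\cdot\nabla v)\cdot u_\infty=0 .
\end{equation}
By \eqref{eq:BS}, \eqref{eq:stab} and the conservation of $b$, there is $\theta$ with $\|u_\infty-T_\theta u_*\|\le C\|u(0)-u_*\|_{H^1}$. The equation of the wave gives
\[
\int\big(u_*\cdot\nabla\p_xu_*\big)\cdot u_*=-c\,\|\p_xu_*\|^2\ne0 .
\]
If $\|u(0)-u_*\|_{H^1}$ is small, this contradicts \eqref{eq:steady} with $v=T_\theta\p_xu_*$. The proof of Theorem \ref{thm:main} is complete. \qed

\begin{proof}[Proof of Corollary \ref{cor:open}]
Given an open $H^s$ neighborhood of $U'$, take $\epsilon$ so small that $\omega_*$ belongs to it. The bounded vorticities in that neighborhood with $\|\omega_0-\omega_*\|<\delta_0$ form a nonempty relatively open set. Part (3) of Theorem \ref{thm:main} applies to all of them.
\end{proof}

\section{Appendix}\label{s:app}

\subsection{Dyadic sums in the critical norm}
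The following estimate is a form of the familiar failure of the embedding $H^{1/2}(\R)\subset L^\infty(\R)$.

\begin{lemma}\label{lem:dyadic}
For $g\in C_c^\infty(\R)$ and $n\ge1$,
\[
\Big\|\sum_{j=1}^ng(2^j\cdot)\Big\|_{H^{1/2}(\R)}\le C_g\sqrt n .
\]
\end{lemma}

\begin{proof}
Let $g_j=g(2^j\cdot)$, so that $\hat g_j(\xi)=2^{-j}\hat g(2^{-j}\xi)$. For $1\le i\le j$,
\[
\int_\R(1+|\xi|)\,|\hat g_i|\,|\hat g_j|\dd\xi\le2^{-j}\|\hat g\|_{L^\infty}\int_\R(1+2^i|\xi|)\,|\hat g(\xi)|\dd\xi\le C\,2^{i-j}.
\]
The sum of these bounds over $1\le i\le j\le n$ is at most $2Cn$.
\end{proof}

\subsection{From the profile to the nonlinearity}

\begin{lemma}\label{lem:whitney}
Every admissible profile $W$ equals $W_F|_I$ for some $F\in\cF$.
\end{lemma}

\begin{proof}
By (A1), the functions $W$ and $\Psi$ extend to smooth even functions on $[-y_0,y_0]$. By (A2), $\xi(z)=z\sqrt{\Psi(z)/z^2}$ is a smooth odd function with $\xi'>0$, and $\xi^2=\Psi$. Thus $W$ is a smooth even function of $\xi$.

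Whitney's theorem \cite{Wh} states that a smooth even function is a smooth function of the square of its variable. So $W=F(\Psi)$ for some $F\in C^\infty([0,\Psi(y_0)])$. We have $F'(\Psi)=W'/\Psi'=-V<0$, also at the endpoints. We extend $F'$ to a smooth negative function on $\R$ that is constant near $+\infty$ and near $-\infty$. Then $F\in\cF$, and $\Psi=\Psi_F$ on $I$ by uniqueness for the ordinary differential equation.
\end{proof}

\end{document}
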